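\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\bx}{\boldsymbol x}\newcommand{\by}{\boldsymbol y}
\newcommand{\bz}{\boldsymbol z}\newcommand{\bg}{\boldsymbol g}
\newcommand{\bu}{\boldsymbol u}\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}\newcommand{\bh}{\boldsymbol h}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\sS}{\mathscr S}
\newcommand{\ALG}{\mathsf{ALG}}\newcommand{\cost}{\mathsf{cost}}
\newcommand{\eps}{\varepsilon}\newcommand{\vone}{\vec 1}\newcommand{\vR}{\vec R}
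\newcommand{\wtH}{\widetilde H}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}\newcommand{\de}{\,\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\KL}{\mathrm{KL}}
\newcommand{\sn}[1]{[\![#1]\!]}

\title{Optimal Lipschitz Constants and Degrees\\ for Optimizing Multi-Species Spherical Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how sensitive to the disorder an algorithm must be in order to come within $\eps$ of the algorithmic threshold $\ALG$ of a multi-species spherical spin glass. For non-degenerate models we construct an algorithm with Lipschitz constant $\exp(O(\eps^{-1/2}))$. This is optimal unless the external field is strong enough to trivialize the landscape, in which case $\eps^{-O(1)}$ suffices. The proof gives an exact formula for the best energy $\ALG_D$ of degree $D$ polynomials, and shows that $\ALG-\ALG_D$ has order $(\log D)^{-2}$ in the non-trivial phase. We also prove that in every model, polynomials of degree $o(N)$ cannot exceed $\ALG$.
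\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the optimization of a random polynomial $H_N$ over a product of $r$ high-dimensional spheres. Huang and Sellke identified an energy $\ALG$ which is the exact limit of algorithms whose dependence on the coefficients of $H_N$ is Lipschitz, with a constant independent of the dimension. They proved in \cite{HS23} that such algorithms cannot exceed $\ALG$. The main theorem of \cite{HS24} gives, for each $\eps>0$, an algorithm reaching $\ALG-\eps$ with an unspecified Lipschitz constant $O_\eps(1)$.

Our first contribution is to find the best possible constant in that theorem, up to a constant factor in the exponent. For non-degenerate models with a weak external field it is $\exp(\Theta(\eps^{-1/2}))$. We obtain this by solving exactly the optimization problem over polynomial algorithms of a given degree. Our second contribution is that these algorithms are optimal far beyond the Lipschitz class, namely among all polynomials of degree $o(N)$.

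\subsection{Problem Description}

Let $\sS=\{1,\dots,r\}$ and let $\vec\lambda\in\R_{>0}^\sS$ have sum $1$. Split $\{1,\dots,N\}$ into blocks $\cI_s$ of sizes $\lambda_sN$, and let $s(i)$ be the block containing $i$. (If only $|\cI_s|/N\to\lambda_s$, then only $o(1)$ terms change below.) Write $\bx_s$ for the part of $\bx\in\R^N$ supported on $\cI_s$, and set
\[
R_s(\bx,\by)=\frac{\la\bx_s,\by_s\ra}{\lambda_sN},\qquad \vR=(R_s)_{s\in\sS},\qquad
\cB_N=\{\bx:R_s(\bx,\bx)\le1\ \ \forall s\}.
\]
Let $\Pi$ be the nearest point projection onto $\cB_N$. A model is specified by $\vec h\in\R_{\ge0}^\sS$ and symmetric tensors $\Gamma^{(p)}=(\gamma_{s_1,\dots,s_p})$ with non-negative entries and $\sum_{p\ge2}2^p\|\Gamma^{(p)}\|_\infty<\infty$. With $\bh=(h_{s(i)})_{i\le N}$ and i.i.d.\ standard Gaussians $G^{(p)}_{i_1,\dots,i_p}$, the Hamiltonian is
\[
H_N(\bx)=\la\bh,\bx\ra+\wtH_N(\bx),\qquad
\wtH_N(\bx)=\sum_{p\ge2}N^{-\frac{p-1}2}\sum_{i_1,\dots,i_p}\gamma_{s(i_1),\dots,s(i_p)}G^{(p)}_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p}.
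\]
Thus $\E\wtH_N(\bx)\wtH_N(\by)=N\xi(\vR(\bx,\by))$, where
\[
\xi(\vec x)=\sum_{p\ge2}\sum_{s_1,\dots,s_p}\gamma_{s_1,\dots,s_p}^2\prod_{j=1}^p\lambda_{s_j}x_{s_j}.
\]
We put $\xi^s=\lambda_s^{-1}\partial_s\xi$. As in \cite{HS24}, the model is \textbf{non-degenerate} if all entries of $\Gamma^{(2)}$ and $\Gamma^{(3)}$ are positive.

Let $\bg$ be the vector of all the Gaussian coefficients, and let $\bg^t=t\bg+\sqrt{1-t^2}\,\bg'$ with $\bg'$ an independent copy. An algorithm is a measurable map $\cA_N$ from $\bg$ to $\cB_N$. It is \textbf{$\tau$-Lipschitz} if it is so for the unnormalized Euclidean distances. A \textbf{degree $D$ algorithm} is one of the form $\Pi\bx(\bg)$, where the coordinates of $\bx$ are polynomials of degree at most $D$ and $\E\|\bx\|^2=O(N)$. Our hardness results extend to randomized algorithms by conditioning on the seed.

\subsection{The Values $\ALG$ and $\ALG_D$}

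The algorithmic threshold is
\begin{equation}\label{eq:ALG}
\ALG=\sup_{\mathsf p,\chi}\ \sum_s\lambda_s\Big[h_s\sqrt{\chi_s(0)}+\int_0^1\sqrt{\chi_s'(u)\,(\mathsf p\cdot\xi^s\circ\chi)'(u)}\de u\Big],
\end{equation}
where $(\mathsf p,\chi):[0,1]\to[0,1]\times[0,1]^\sS$ ranges over non-decreasing piecewise $C^1$ paths. This is \cite[Equation (1.7)]{HS23}, written without fixing a parametrization or the endpoint. Following that paper, $\vec x\in(0,1]^\sS$ is \textbf{super-solvable} if
\[
M^*(\vec x)=\operatorname{diag}\Big(\frac{\lambda_s(\xi^s(\vec x)+h_s^2)}{x_s}\Big)_{s\in\sS}-\nabla^2\xi(\vec x)
\]
is positive semidefinite, and \textbf{strictly sub-solvable} otherwise. Super-solvability of $\vone$ says that the external field is strong. A non-degenerate model with $\vec h=0$ has $\vone$ strictly sub-solvable.

Our main result is as follows. Throughout, $C$ and $c$ are positive constants depending only on the model.

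\begin{theorem}\label{thm:main}
Let the model be non-degenerate and let $\eps>0$ be small.
\begin{enumerate}
\item[(a)] There is an $\exp(C\eps^{-1/2})$-Lipschitz algorithm with
\[
\P[H_N(\cA_N)/N\ge\ALG-\eps]\ge1-e^{-c_\eps N}
\]
for some $c_\eps>0$ and all large $N$. If $\vone$ is super-solvable, the Lipschitz constant can be taken to be $\eps^{-C}$.
\item[(b)] If $\vone$ is strictly sub-solvable, then for all large $N$ every $\exp(c\eps^{-1/2})$-Lipschitz algorithm satisfies $\P[H_N(\cA_N)/N\ge\ALG-\eps]\le e^{-c_\eps N}$.
\end{enumerate}
\end{theorem}

Both parts come from a second variational problem.

\begin{definition}
A \textbf{profile} is a family of power series $\Phi_s(t)=\sum_{k\ge0}\Phi_{s,k}t^k$, $s\in\sS$, with $\Phi_{s,k}\ge0$ and $\Phi_s(1)\le1$. Define $\Psi=\Psi[\Phi]$ and the energy $\cE(\Phi)$ by
\[
\Psi_s(t)=\sum_{k\ge0}\Psi_{s,k}t^k=h_s^2+t\,\xi^s(\Phi(t)),\qquad
\cE(\Phi)=\sum_s\lambda_s\sum_{k\ge0}\sqrt{\Phi_{s,k}\Psi_{s,k}}.
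\]
Let $\ALG_D$ be the maximum of $\cE(\Phi)$ over profiles of degree at most $D$.
\end{definition}

Here $\Phi_{s,k}$ will be the weight of the output in Hermite degree $k$, and $\Psi_{s,k}$ the corresponding weight of the Onsager-corrected gradient at the output.

\begin{theorem}\label{thm:D}
For every model, every $D\ge1$ and every $\eps\in(0,1/2]$:
\begin{enumerate}
\item[(a)] There are a degree $D$ algorithm and a $(D/\eps)^C$-Lipschitz algorithm which, with probability at least $1-e^{-c_{D,\eps}N}$ for large $N$, have the same output and reach energy $H_N/N\ge\ALG_D-\eps$.
\item[(b)] Every degree $D$ algorithm satisfies $\P[H_N(\cA_N)/N\ge\ALG_D+\eps]\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:rate}
For every model, $\ALG_D\uparrow\ALG$. For a non-degenerate model and $D\ge2$,
\[
\frac c{\log^2D}\le\ALG-\ALG_D\le\frac C{\log^2D}
\]
if $\vone$ is strictly sub-solvable, while $\ALG-\ALG_D\le CD^{-1/3}$ if $\vone$ is super-solvable.
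\end{theorem}

These two theorems contain \cite[Theorem 1]{HS24} for every model. The output can be computed, up to an error $o(\sqrt N)$, from a number of gradient evaluations independent of $N$ (Proposition~\ref{prop:amp}). Some hypothesis is needed for the logarithmic lower bound: for $r=1$, $h=0$ and $\xi(x)=x^2$ we have $\Psi_k=2\Phi_{k-1}$, so that $\ALG_D=\sqrt2\cos\frac\pi{D+2}$.

Our last result shows that nothing is gained by letting the degree grow sublinearly.

\begin{theorem}\label{thm:oN}
For every model and $\eps>0$ there is $\delta>0$ such that the following holds for large $N$. If
\begin{equation}\label{eq:stable}
\E\|\cA_N(\bg)-\cA_N(\bg^t)\|^2\le\delta N^2(1-t)\qquad\forall t\in[0,1],
\end{equation}
then $\P[H_N(\cA_N)/N\ge\ALG+\eps]\le\eps$. In particular, algorithms of degree $D=o(N)$ exceed $\ALG+\eps$ with probability $o(1)$.
\end{theorem}

The last sentence follows because $\E\|\bx(\bg)-\bx(\bg^t)\|^2\le2(1-t^D)\E\|\bx\|^2$ in degree $D$. Hence $\ALG$ is the exact threshold for all degrees $1\ll D\ll N$. For one species, degree $O(N)$ already reaches the ground state \cite[Section 3.5]{HS25}.

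Algorithms reaching $\ALG$ originate in \cite{Sub21,Mon19,AMS21}. The matching hardness results \cite{HS21,HS23} use the branching overlap gap property and need overlap concentration, which polynomials need not have. Sharp Lipschitz thresholds were recently found for other models in \cite{HSS26,MS26}. For polynomials, \cite{GJW20,HS25} proved hardness near the ground state of pure even models, the latter up to degree $o(N)$. The closest result to Theorem~\ref{thm:oN} is due to Sellke \cite{Sel25}, who proved hardness at $\ALG$ for pure one-species models and bounded degree. Both \cite{HS25} and \cite{Sel25} ask whether the threshold given by the branching overlap gap property holds for low degree polynomials in general. Theorem~\ref{thm:oN} answers this for spherical models. We do not determine the constant in the exponent of Theorem~\ref{thm:main}, or the rate in Theorem~\ref{thm:rate} for general degenerate models.

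We prove Theorem~\ref{thm:D}(a) in Section~\ref{sec:alg}, by a form of approximate message passing (AMP) indexed by Hermite degree. The link between AMP and polynomials indexed by trees goes back to \cite{BLM15}; see \cite{JP24}, and \cite{MW22,FJSW26} for estimation problems. Multiplying the Lipschitz constants of the $D$ steps would give a bound at least exponential in $D$. Instead we prove state evolution with a large deviation rate polynomial in $1/D$, and apply Markov's inequality for derivatives of polynomials. Section~\ref{sec:hard} proves Theorem~\ref{thm:D}(b) by Gaussian integration by parts, together with a decomposition in the spirit of \cite{Kan12,DS14}. Section~\ref{sec:rate} proves Theorems~\ref{thm:rate} and~\ref{thm:main}; its upper bound uses the two-stage scheme of \cite{HS24}. Section~\ref{sec:ext} gives the fast implementation and proves Theorem~\ref{thm:oN}.

\subsection{Notations}\label{subsec:not}

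For $\vec a\in\R^\sS$ we write $\vec a\diamond\bx=\sum_sa_s\bx_s$. The order $\preceq$ is entrywise for vectors and coefficientwise for power series, and $[t^k]$ extracts a coefficient. Constants in $O(\cdot)$ may depend on everything except $N$. By \cite[Proposition 1.13]{HS23}, there is a set $K_N$ of probability at least $1-e^{-cN}$ on which $\|\nabla\wtH_N\|\le C\sqrt N$, and hence $|\wtH_N|\le CN$, throughout $\cB_N$.

\begin{lemma}\label{lem:cont}
(a) Let two models have the same $\vec\lambda$, $\vec h$ and disorder, and let $L=\sum_pp\|\Gamma^{(p)}-\Gamma'^{(p)}\|_\infty$. Their values of $\ALG$, and of $\cE(\Phi)$, differ by at most $L$. With probability at least $1-2e^{-N/2}$ their Hamiltonians differ by at most $2LN$ on $\cB_N$.

(b) If $\widetilde\Phi\preceq\Phi$ are profiles and $\|\Phi(1)-\widetilde\Phi(1)\|_\infty\le m$, then $0\le\cE(\Phi)-\cE(\widetilde\Phi)\le C\sqrt m$.
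\end{lemma}

\begin{proof}
For $k\ge1$ the quantity $\sqrt{\Psi_{s,k}}$ is a seminorm in $\Gamma$, and so is the integrand in \eqref{eq:ALG}. The first claim of (a) follows from the triangle and Cauchy--Schwarz inequalities. The difference of the Hamiltonians has increments of variance at most $L^2\|\bx-\by\|^2$, so the second follows from the Sudakov--Fernique and Borell--TIS inequalities. For (b), use $\sqrt{ab}-\sqrt{a'b'}\le\sqrt{(a-a')b}+\sqrt{a'(b-b')}$ and Cauchy--Schwarz.
\end{proof}

By part (a), in proving Theorems~\ref{thm:D}(b) and~\ref{thm:oN} we may assume that $\xi$ is a polynomial. We may also replace the algorithm (or its polynomial $\bx$) by its conditional expectation given finitely many coordinates of $\bg$. This preserves the degree and \eqref{eq:stable}, and is an arbitrarily small change in $L^2$. So we take $\bg\in\R^M$ with $M=M(N)$ finite. No estimate will depend on $M$.

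\section{Achieving Energy $\ALG_D$}\label{sec:alg}

In this section we prove Theorem~\ref{thm:D}(a).

\subsection{Review of Gaussian Calculus}

Let $\xi$ be a polynomial of degree $\bar p$, and write $\wtH_N(\bx)=\la\bg,\varphi(\bx)\ra$, so that $\la\varphi(\bx),\varphi(\by)\ra=N\xi(\vR(\bx,\by))$. View the $j$-th derivative $\varphi^{(j)}(\bx)$ as a linear map on the Euclidean space $(\R^N)^{\otimes j}$. For real or complex $\bx$,
\begin{equation}\label{eq:phi}
\|\varphi^{(j)}(\bx)\|_\op\le N^{\frac{1-j}2}\sum_{p\ge j}p^j\|\Gamma^{(p)}\|_\infty\big(\|\bx\|^2/N\big)^{\frac{p-j}2}.
\end{equation}
Differentiating the covariance gives, with $\vR=\vR(\bx,\by)$,
\begin{equation}\label{eq:cov}
\sum_{i\in\cI_s}\la\partial_i\varphi(\bx),\partial_i\varphi(\by)\ra=\lambda_sN\xi^s(\vR)+\lambda_s^{-1}R_s\,\partial_s^2\xi(\vR).
\end{equation}

For a polynomial vector field $\bv$ on $\R^M$, let $\nabla^*\bv=\la\bg,\bv\ra-\operatorname{div}\bv$ be its Gaussian divergence. Let $P_tF(\bg)=\E[F(\bg^t)\mid\bg]$ for $|t|\le1$; this multiplies the Hermite component of degree $k$ by $t^k$. We recall from \cite[Chapter 1]{Nua06} that $\E[F\nabla^*\bv]=\E\la\nabla F,\bv\ra$, that $P_t\nabla^*=t\nabla^*P_t$, and that
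\[
\nabla^*(F\bv)=F\nabla^*\bv-\la\nabla F,\bv\ra,\qquad \partial_a\nabla^*\bv=v_a+\nabla^*\partial_a\bv.
\]
The last two rules give
\begin{equation}\label{eq:prod}
\nabla^*\bu\cdot\nabla^*\bv=\la\bu,\bv\ra+\nabla^*\big(\bu\,\nabla^*\bv+(\nabla\bv)\bu\big)+\Tr(\nabla\bu\,\nabla\bv).
\end{equation}
For a polynomial map $\bx:\R^M\to\R^N$, define the \textbf{corrected gradient} $\bz[\bx]\in\R^N$ by
\begin{equation}\label{eq:z}
z[\bx]_i=\nabla^*\big(\partial_i\varphi(\bx)\big)=\partial_i\wtH_N(\bx)-\sum_j\la\nabla x_j,\partial_i\partial_j\varphi(\bx)\ra.
\end{equation}

\begin{lemma}\label{lem:id}
Let $\bx,\by$ be polynomial maps.
\begin{enumerate}
\item[(a)] $\wtH_N(\bx)-\la\bx,\bz[\bx]\ra=\nabla^*\big(\varphi(\bx)-\varphi'(\bx)\bx\big)$.
\item[(b)] $\la\bz[\bx]_s,\bz[\by]_s\ra=\lambda_sN\xi^s(\vR(\bx,\by))+\nabla^*\big(\varphi'(\bx)\bz[\by]_s+\bb\big)+e$, where $\|\bb\|$ and $|e|$ are bounded by a fixed polynomial in $N^{-1/2}(\|\bx\|+\|\by\|+\|\nabla\bx\|_F+\|\nabla\by\|_F)$.
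\item[(c)] If $\bx$ has bounded degree and $\E\|\bx\|^2=O(N)$, then for $t\in[0,1]$,
\[
\E R_s\big(\bz[\bx](\bg),\bz[\bx](\bg^t)\big)=t\,\E\,\xi^s\big(\vR(\bx(\bg),\bx(\bg^t))\big)+O(1/N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\wtH_N(\bx)-\nabla^*\varphi(\bx)$ and $\la\bx,\bz[\bx]\ra-\nabla^*(\varphi'(\bx)\bx)$ equal $\Tr(\nabla\bx\,\varphi'(\bx))$. This is (a).

For (b), apply \eqref{eq:prod} to $\bu_i=\partial_i\varphi(\bx)$ and $\bv_i=\partial_i\varphi(\by)$, sum over $i\in\cI_s$, and use \eqref{eq:cov}. The vector $\bb=\sum_i(\nabla\bv_i)\bu_i$ is $\varphi''(\by)$ applied to the columns of $\nabla\by\,\varphi'(\bx)$ indexed by $\cI_s$. So $\|\bb\|\le\|\varphi''(\by)\|_\op\|\varphi'(\bx)\|_\op\|\nabla\by\|_F$. Next write $\nabla\bu_i=B_i\nabla\bx$ and $\nabla\bv_i=B_i'\nabla\by$, where $B_i=\partial_i\varphi'(\bx)$ and $B_i'=\partial_i\varphi'(\by)$. Then
\[
\sum_i|\Tr(\nabla\bu_i\nabla\bv_i)|\le\sum_i\|\nabla\bx\,B_i'\|_F\|\nabla\by\,B_i\|_F\le\|\varphi''(\bx)\|_\op\|\varphi''(\by)\|_\op\|\nabla\bx\|_F\|\nabla\by\|_F.
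\]
Now (b) follows from \eqref{eq:phi}.

For (c), the rule $P_t\nabla^*=t\nabla^*P_t$ and \eqref{eq:prod} give
\[
\E[\nabla^*\bu\cdot P_t\nabla^*\bu]=t\,\E\la\bu(\bg),\bu(\bg^t)\ra+t^2\,\E\Tr\big(\nabla\bu(\bg)\nabla\bu(\bg^t)\big).
\]
The same estimates apply. All moments of $\|\bx\|/\sqrt N$ and $\|\nabla\bx\|_F/\sqrt N$ are bounded, by hypercontractivity.
\end{proof}

\subsection{Large Deviations for Divergences}

For $\eta\in(0,1]$ and a sequence of random variables $F=F_N$, let
\[
\sn F=\inf\Big\{a>0:\limsup_{N\to\infty}N^{-1}\log\P[|F|>a]\le-\eta^2\Big\}.
\]
This is subadditive and submultiplicative, and $\sn{F^2}=\sn F^2$. Put $|\bg|_*=1+N^{-1/2}\max_{p\le\bar p}\|G^{(p)}\|_\op$, where the norm is the injective one. Each $\|G^{(p)}\|_\op$ is $1$-Lipschitz with mean $O(\sqrt N)$. Hence $\sn{|\bg|_*}=O(1)$, uniformly in $\eta$. Splitting according to whether $|\bg|_*$ exceeds a large constant shows that
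\begin{equation}\label{eq:tail}
\E\big[F^21_{|F|>a}\big]\le e^{-\eta^2N+o(N)}\qquad\text{if }a>\sn F\text{ and }|F|\le(N|\bg|_*)^{O(1)}.
\end{equation}

Let $\mathcal T_n=\{\cos(j\pi/n)/\cosh(1/n):0\le j\le n\}$, and note that $t^2/(1-t^2)\le n^2$ on $\mathcal T_n$. If $F$ is a polynomial of degree at most $n$, then so is $t\mapsto P_tF(\bg)$. Lagrange interpolation at the extrema of the Chebyshev polynomial, whose value at $\cosh(1/n)$ is $\cosh1$, gives
\begin{equation}\label{eq:cheb}
|F(\bg)|\le\cosh(1)\max_{t\in\mathcal T_n}|P_tF(\bg)|.
\end{equation}

The next estimate is useful because it does not involve the derivatives of $\bv$.

\begin{lemma}\label{lem:LD}
Let $\bv$ be a polynomial vector field of degree less than $n$, with $\|\bv\|\le(N|\bg|_*)^{O(1)}$. Then $\sn{\nabla^*\bv/N}\le3n\eta\,\sn{\|\bv\|/\sqrt N}$.
\end{lemma}

\begin{proof}
Let $F=\pm\nabla^*\bv$, $t\in\mathcal T_n$, $b>\sn{\|\bv\|/\sqrt N}$ and $\eta_1<\eta$. Suppose that $\{P_tF>aN\}$ has probability at least $e^{-\eta_1^2N}$ for infinitely many $N$. Let $f\le e^{\eta_1^2N}$ be its indicator divided by its probability. Then
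\[
aN\le\E[F\,P_tf]\le\E\big[\|\bv\|^2P_tf\big]^{1/2}\,\E\big[\|\nabla P_tf\|^2/P_tf\big]^{1/2}.
\]
The first expectation is at most $b^2N+o(N)$, by \eqref{eq:tail}. By the reverse logarithmic Sobolev inequality \cite[Section 5.5]{BGL14}, the second is at most $\frac{2t^2}{1-t^2}\E[f\log f]\le2n^2\eta^2N$. So $a\le\sqrt2\,n\eta b$. Therefore $\sn{P_tF/N}\le\sqrt2\,n\eta b$, and \eqref{eq:cheb} completes the proof.
\end{proof}

\subsection{The Iteration and Its State Evolution}

Fix $D$ and $\eps$, and put $\Lambda=D/\eps\ge2$. Discard the interactions of order above $\bar p=\lceil2\log_2(1/\eps)\rceil+1$, and add $\eps$ to every entry of $\Gamma^{(2)}$. Take a maximizer for $\ALG_D$ and mix it with weight $\eps^2$ with the uniform distribution on $\{0,\dots,D\}$. By Lemma~\ref{lem:cont} these changes cost $C\eps$ in energy, which is harmless after rescaling $\eps$. The resulting profile $\Phi$ satisfies
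\[
\Phi_{s,k}\ge\Lambda^{-C}\quad(0\le k\le D),\qquad\Psi_{s,k}\ge2\lambda_s\eps^2\Phi_{s,k-1}\ge\Lambda^{-C}\quad(1\le k\le D).
\]
The constants $C$ below are uniform in $D$ and $\eps$.

Let $\bx_0$ have entries $\sqrt{\Phi_{s(i),0}}$, and let $a_{s,k}=\sqrt{\Phi_{s,k}/\Psi_{s,k}}$. With $\bx(\theta)=\sum_{k=0}^D\theta^k\bx_k$, define
\begin{equation}\label{eq:iter}
\bz_k=[\theta^{k-1}]\,\bz[\bx(\theta)]\quad(k\ge1),\qquad\bx_k=\vec a_k\diamond\bz_k\quad(1\le k\le D).
\end{equation}
This is a recursion, since $\bz_k$ involves only $\bx_0,\dots,\bx_{k-1}$. The entries of $\bz_k$ are the divergences of the columns of $U_k=[\theta^{k-1}]\varphi'(\bx(\theta))$. By induction $U_k$ has degree at most $k-1$, and $\bz_k$ has degree at most $k$. Our polynomial is $\bx=\sum_{k=0}^D\bx_k$.

We first need crude bounds. Call a polynomial map $\by$ of bounded degree \textbf{tame} if $\|\nabla^j\by\|_\op\le O(N^{(1-j)/2})|\bg|_*^{O(1)}$ for all $j\ge0$. If $\by$ is tame then so is $\bz[\by]$. For the first term of \eqref{eq:z} this is the Leibniz rule. The second term, tested against a unit vector $\bw$, is the trace of the $N\times N$ matrix $\nabla\by\cdot\varphi''(\by)[\bw,\cdot]$. By \eqref{eq:phi}, the $j$-th derivative of this matrix in unit directions has operator norm $O(N^{-(1+j)/2})|\bg|_*^{O(1)}$, as required. Coefficients in $\theta$ are linear combinations of finitely many values, so all $\bx_k$ and $\bz_k$ are tame. In particular $\E\|\bx\|^2=O(N)$.

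\begin{proposition}\label{prop:SE}
Let $w_k=k+1/\bar p$. There is $C$ such that for $0<\sigma\le\Lambda^{-C}$ and $\eta=\sigma^2$, the errors $E_{s,kl}=R_s(\bx_k,\bx_l)-1_{k=l}\Phi_{s,k}$ satisfy
\[
\sn{E_{s,kl}}\le\sigma\sqrt{w_k\Phi_{s,k}\,w_l\Phi_{s,l}},\qquad0\le k,l\le D.
\]
\end{proposition}

\begin{proof}
We induct on $m=\max(k,l)$, starting from $E_{s,00}=0$. By the induction hypothesis, $\sn{\sum_{i,j<m}|E_{s,ij}|}\le\sigma(D+1)^2\le1/2$. Hence $\sn{\sup_{|\theta|=1}\|\sum_{j<m}\theta^j\bx_j\|^2/N}\le3/2$. Cauchy's integral formula and \eqref{eq:phi} give $\sn{\|U_k\|_\op}\le C$ for $k\le m$.

Let $1\le k,l\le m$. Apply Lemma~\ref{lem:id}(b) to $\bx(\theta)$ and $\bx(\theta')$, and extract the coefficient of $\theta^{k-1}\theta'^{\,l-1}$. The terms $\bb$ and $e$ are $O(1)|\bg|_*^{O(1)}$ by tameness, so Lemma~\ref{lem:LD} gives
\begin{equation}\label{eq:zz}
\sn{R_s(\bz_k,\bz_l)-[\theta^{k-1}\theta'^{\,l-1}]\,\xi^s(\vR(\bx(\theta),\bx(\theta')))}\le CD\eta\,\sn{\|\bz_l\|/\sqrt N}.
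\end{equation}
Taking $k=l$ shows that $Z=\sn{\|\bz_l\|/\sqrt N}$ satisfies $Z^2\le C+CD\eta Z$. As $Z$ is finite by tameness, $Z\le C$.

Now expand $\xi^s$ around $\Phi(\theta\theta')$. Only indices below $m$ contribute to the coefficient in \eqref{eq:zz}. The zeroth order term is $1_{k=l}\Psi_{s,k}$, and the terms of order two and higher contribute at most $C\sigma^2D^4$. With
\[
c_{ss',n}=[t^n]\,\partial_{s'}\xi^s(\Phi(t))\ge0,
\]
the linear term is $\sum_{s',n}c_{ss',n}E_{s',k-1-n,\,l-1-n}$. By induction and Cauchy--Schwarz, its $\sn\cdot$ is at most $\sigma\sqrt{S_kS_l}$, where
\begin{align*}
S_k&=\sum_{s',n}c_{ss',n}\,w_{k-1-n}\Phi_{s',k-1-n}=[t^{k-1}]\sum_{s'}\partial_{s'}\xi^s(\Phi(t))\Big(t\Phi_{s'}'(t)+\frac{\Phi_{s'}(t)}{\bar p}\Big)\\
&\le\Big(k-1+\frac{\bar p-1}{\bar p}\Big)\Psi_{s,k}=\Big(w_k-\frac2{\bar p}\Big)\Psi_{s,k}.
\end{align*}
The inequality uses that $\xi^s$ has degree at most $\bar p-1$. Multiplying by $a_{s,k}a_{s,l}$, we obtain
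\[
\frac{\sn{E_{s,kl}}}{\sqrt{\Phi_{s,k}\Phi_{s,l}}}\le\sigma\Big(\sqrt{w_kw_l}-\frac2{\bar p}\Big)+\Lambda^{C}\sigma^2.
\]
This closes the induction for $k,l\ge1$ when $\sigma$ is a small enough power of $1/\Lambda$.

Finally $\la(\bx_0)_s,\bz_l\ra=\nabla^*(U_l(\bx_0)_s)$, since $\bx_0$ is deterministic. Lemma~\ref{lem:LD} gives $\sn{R_s(\bx_0,\bz_l)}\le CD\sigma^2$, which suffices for $k=0$.
\end{proof}

\subsection{The Lipschitz Constant}

\begin{proof}[Proof of Theorem~\ref{thm:D}(a)]
We first compute the energy. By Lemmas~\ref{lem:id}(a) and~\ref{lem:LD}, $\sn{(\wtH_N(\bx)-\la\bx,\bz[\bx]\ra)/N}=O(\sigma)$. Here $\bz[\bx]=\sum_{l\ge1}\bz_l$ is a finite sum. The computation in Proposition~\ref{prop:SE} applies to $l>D$ as well, and shows that
\[
\sn{R_s(\bx_k,\bz_l)-1_{k=l}\sqrt{\Phi_{s,k}\Psi_{s,k}}}=O(\sigma),\qquad0\le k\le D,\ l\ge1.
\]
Since $\bh_s$ is a multiple of $(\bx_0)_s$, the field contributes $\sum_s\lambda_sh_s\sqrt{\Phi_{s,0}}+O(\sigma)$. Also $\sn{\|\bx-\Pi\bx\|/\sqrt N}=O(\sigma)$. Thus $\sn{H_N(\Pi\bx)/N-\cE(\Phi)}=O(\sigma)$. Taking $\sigma$ small gives energy $\cE(\Phi)-\eps$ with exponentially high probability.

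Now take $\sigma=\Lambda^{-C}$, so that $\sn{\|\bx\|/\sqrt N}<2$. Let $F=\|\bx\|\,1\{\|\bx\|>2\sqrt N\}$ and
\[
\mathcal G=\big\{\bg:P_t(F^2)(\bg)\le e^{-\eta^2N/2}\ \ \forall t\in\mathcal T_D\big\}.
\]
By \eqref{eq:tail}, $\P[\bg\notin\mathcal G]\le e^{-\eta^2N/3}$ for large $N$. Let $\bg\in\mathcal G$ and $\|\bv\|\le\varrho:=\eta\sqrt N/(2D)$. Replacing $\bg$ by $\bg+\bv$ shifts the conditional law of $\bg^t$, with a likelihood ratio of second moment $\exp(t^2\|\bv\|^2/(1-t^2))\le e^{\eta^2N/4}$. By Cauchy--Schwarz, $P_tF(\bg+\bv)\le1$, and so $\|P_t\bx(\bg+\bv)\|\le2\sqrt N+1$. Applying \eqref{eq:cheb} to linear functionals of $\bx$ gives
\[
\|\bx(\bg+\bv)\|\le4\sqrt N\qquad\text{for all }\bg\in\mathcal G,\ \|\bv\|\le\varrho.
\]

Markov's inequality states that a polynomial of degree $D$ bounded by $B$ on $[-\varrho,\varrho]$ has derivative at most $D^2B/\varrho$ there. Apply it along the line through $\bg,\bg'\in\mathcal G$. If $\|\bg-\bg'\|\le\varrho$, it gives $\|\bx(\bg)-\bx(\bg')\|\le8D^3\eta^{-1}\|\bg-\bg'\|$. Otherwise $\|\bx(\bg)-\bx(\bg')\|\le8\sqrt N\le16D\eta^{-1}\|\bg-\bg'\|$. So $\bx$ is $\Lambda^C$-Lipschitz on $\mathcal G$. Extend it from $\mathcal G$ by Kirszbraun's theorem, and compose with $\Pi$.
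\end{proof}

\section{Hardness at Degree $D$}\label{sec:hard}

In this section we prove Theorem~\ref{thm:D}(b), with the reductions of Subsection~\ref{subsec:not} in force. Suppose that some degree $D$ algorithm $\Pi\bx$ exceeds $\ALG_D+\eps$ with probability bounded below along a subsequence. Fix a non-principal ultrafilter containing this subsequence, and take all limits along it.

Let $\mathcal H_D$ be the Hilbert space (ultraproduct) of sequences of $\R^N$-valued polynomials $\by$ of degree at most $D$ with $\E\|\by\|^2=O(N)$. Its squared norm is $\lim\E\|\by\|^2/N$, and null sequences are identified with $0$. Call $\by$ \textbf{diffuse} if $\lim\E\|\nabla\by\|_\op^2/N=0$. Linear combinations of diffuse sequences are diffuse.

\begin{lemma}\label{lem:diffuse}
If $\by\in\mathcal H_D$ is diffuse, then $H_N(\Pi\by)/N\le\ALG_D+o(1)$ with probability tending to $1$.
\end{lemma}

\begin{proof}
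By hypercontractivity all moments of $\|\by\|/\sqrt N$ and $\|\nabla\by\|_F/\sqrt N$ are bounded. The Poincar\'e inequality then shows that $\vR(\by(\bg),\by(\bg^t))$ has vanishing variance. So does $H_N(\by)/N$, whose gradient is $(\varphi(\by)+\nabla\by^{\mathsf T}\nabla H_N(\by))/N$. In particular $\Pi\by$ is within $o(\sqrt N)$ of $\vec b\diamond\by$ for a deterministic $\vec b$. So we may assume $\lim\E\vR(\by,\by)\preceq\vone$, and it remains to bound $\E H_N(\by)$.

Let $\by^{(k)}$ be the Hermite component of degree $k$, and let $\Phi_{s,k}=\lim\E R_s(\by^{(k)},\by^{(k)})$. Then $\Phi$ is a profile and $\vR(\by(\bg),\by(\bg^t))\to\Phi(t)$. Put $\bw=\bh+\bz[\by]$. Since $\E\bz[\by]=0$, Lemma~\ref{lem:id}(c) gives
\[
\sum_kt^k\,\E R_s(\bw^{(k)},\bw^{(k)})\to h_s^2+t\,\xi^s(\Phi(t))=\Psi_s(t).
\]
These are polynomials of bounded degree, so their coefficients converge. By Lemma~\ref{lem:id}(a) and Cauchy--Schwarz in each species and degree,
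\[
\E H_N(\by)/N=\sum_{s,k}\lambda_s\,\E R_s(\by^{(k)},\bw^{(k)})\le\cE(\Phi)+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:struct}
Let $\mathcal M_D\subseteq\mathcal H_D$ be the closed span of the products $F\by$, where $\by$ is diffuse, $F$ is a sequence of scalar polynomials with $\E F^2=O(1)$, and $\deg F+\deg\by\le D$. Then $\mathcal M_D=\mathcal H_D$.
\end{lemma}

\begin{proof}
We induct on $D$; constants are diffuse. Let $\by\in\mathcal H_D$ be orthogonal to $\mathcal M_D$. Since $\mathcal M_D\supseteq\mathcal H_{D-1}$, we may take $\by$ to be a pure Hermite polynomial $I_D(f)$, with $f\in\R^N\otimes\mathrm{Sym}^D(\R^M)$ and $\|f\|=O(\sqrt N)$.

Let $1\le j\le D$. Multiplication by a scalar sequence $F$ of degree $j$ is bounded from $\mathcal H_{D-j}$ to $\mathcal H_D$, by hypercontractivity. By induction, $\mathcal M_D$ therefore contains $F\bw$ for every $\bw\in\mathcal H_{D-j}$. Take $F=I_j(u)$ and $\bw=I_{D-j}(B)$, so that $\E\la\by,F\bw\ra=D!\la f,u\otimes B\ra$. Optimizing over $\|u\|=1$ and $\|B\|=\sqrt N$, we find that $f$ has operator norm $o(\sqrt N)$ as a matrix whose rows are indexed by $j$ of its Gaussian indices.

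By the product formula \cite[Proposition 1.1.3]{Nua06}, the Hermite components of $\nabla\by^{\mathsf T}\nabla\by$ are given by contractions of $f$ with itself over the $\R^N$ index and at most $D-1$ Gaussian indices. Each contraction has Euclidean norm at most $o(\sqrt N)\|f\|=o(N)$. Hence $\E\|\nabla\by\|_\op^4\le\E\|\nabla\by^{\mathsf T}\nabla\by\|_F^2=o(N^2)$. So $\by$ is diffuse, lies in $\mathcal M_D$, and is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(b)]
By Lemma~\ref{lem:struct}, $\bx$ is arbitrarily close in $\mathcal H_D$ to a finite sum $\bx'=\sum_{j\le m}F_j\by_j$ with each $\by_j$ diffuse. As $H_N$ is $C\sqrt N$-Lipschitz on $\cB_N$ when $\bg\in K_N$, we can arrange that $\Pi\bx'$ exceeds $\ALG_D+\eps/2$ with probability bounded below. The variables $F_j$ and $\|\by_j\|/\sqrt N$ are tight. So there is a finite set of $a\in\R^m$ such that, with probability bounded below, some $\Pi\sum_ja_j\by_j$ exceeds $\ALG_D+\eps/4$. This contradicts Lemma~\ref{lem:diffuse}.
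\end{proof}

\section{Comparing $\ALG_D$ with $\ALG$}\label{sec:rate}

In this section we prove Theorems~\ref{thm:rate} and~\ref{thm:main}. For a profile $\Phi$ and $t\in(0,1)$ let
\[
d_s(t)=\sqrt{\Phi_s'(t)\Psi_s'(t)}-\sum_{k\ge1}kt^{k-1}\sqrt{\Phi_{s,k}\Psi_{s,k}},\qquad d(t)=\sum_s\lambda_sd_s(t).
\]
By Cauchy--Schwarz, $d_s\ge0$. Using the path $(\mathsf p,\chi)=(t,\Phi(t))$ in \eqref{eq:ALG}, stopped at a time increasing to $1$, gives
\begin{equation}\label{eq:deficit}
\cE(\Phi)+\int_0^1d(t)\de t\le\ALG.
\end{equation}
Thus $\ALG_D\le\ALG$. By Lemma~\ref{lem:cont}(a), it suffices to prove $\ALG_D\to\ALG$ for non-degenerate models. We assume non-degeneracy for the rest of the section, so that all second and third partial derivatives of $\xi$ lie in $[c,C]$ on $[0,1]^\sS$.

\begin{proposition}[{\cite[Theorem 3]{HS23}; \cite[Section 1.2 and Definition 2.1]{HS24}}]\label{prop:max}
There are $q_1\in[0,1]$ and an increasing $C^2$ path $\chi:[q_1,1]\to[0,1]^\sS$ with $\la\vec\lambda,\chi(q)\ra=q$ such that, with $\vec b=\chi(q_1)$,
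\[
\ALG=\sum_s\lambda_s\Big[\sqrt{b_s(\xi^s(\vec b)+h_s^2)}+\int_{q_1}^1\sqrt{\chi_s'(q)(\xi^s\circ\chi)'(q)}\de q\Big].
\]
If $\vec h=0$ then $\vec b=0$. Otherwise $\vec b\in(0,1]^\sS$ is super-solvable. If $\vone$ is super-solvable then $q_1=1$.
\end{proposition}

We follow the two stages of \cite{HS24}, the first of which goes back to \cite{Bol14}, and keep track of the \emph{mean degree} $\la\vec\lambda,\Phi'(1)\ra$. Fix a large integer $T$.

\subsection{Stage I: The Root}

If $\vec h=0$, let $\Theta^0=0$. Otherwise put $a_s^2=b_s/(\xi^s(\vec b)+h_s^2)$, and let $\Theta^0$ be the $T$-th iterate of the map $\Phi\mapsto(a_s^2\Psi_s[\Phi])_s$, started from $0$. The iterates increase coefficientwise, so
\begin{equation}\label{eq:root}
\Theta^0_s\preceq a_s^2\Psi_s[\Theta^0].
\end{equation}
Their values at $t=1$ are the iterates of $\alpha_s(\vec x)=a_s^2(h_s^2+\xi^s(\vec x))$, which has $\vec b$ as a fixed point.

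The Jacobian $J=\nabla\alpha(\vec b)$ has positive entries, and super-solvability of $\vec b$ says that its Perron eigenvalue is at most $1$. Let $\vec u$ be its positive left Perron vector. For $0\preceq\vec w\preceq\vec b$, Taylor's formula gives $b_s-\alpha_s(\vec b-\vec w)\le(J\vec w)_s-c\|\vec w\|^2$. Hence the gap $m=\la\vec u,\vec w\ra$ to the fixed point drops by at least $cm^2$ in each iteration. Also the vector $\vec\kappa=\Phi'(1)$ is replaced in each iteration by a vector $\preceq\vec b+J\vec\kappa$, so $\la\vec u,\vec\kappa\ra$ grows by at most $C$. Therefore
\begin{equation}\label{eq:root2}
0\preceq\vec b-\Theta^0(1)\preceq(C/T)\vone,\qquad\la\vec\lambda,(\Theta^0)'(1)\ra\le CT.
\end{equation}

If $\vone$ is super-solvable, \eqref{eq:root} and \eqref{eq:root2} give $\cE(\Theta^0)\ge\sum_s\lambda_s\Theta^0_s(1)/a_s\ge\ALG-C/T$. Truncating at degree $T^3$ removes mass at most $C/T^2$. By Lemma~\ref{lem:cont}(b), $\ALG-\ALG_D\le CD^{-1/3}$.

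\subsection{Stage II: The Tree}

Suppose $q_1<1$. Let $\delta=(1-q_1)/T$ and $\chi^\ell=\chi(q_1+\ell\delta)$. Set $\Theta^1=\Theta^0+\chi^1-\Theta^0(1)$, and for $1\le\ell<T$,
\[
\Theta^{\ell+1}_s=\Theta^\ell_s+a_{s,\ell}^2\,t\big(\xi^s(\Theta^\ell)-\xi^s(\Theta^{\ell-1})\big),
\]
where $a_{s,\ell}$ is chosen so that $\Theta^{\ell+1}(1)=\chi^{\ell+1}$. The series $\Psi_s[\Theta^T]$ dominates the sum of $\Psi_s[\Theta^0]$ and the increments $t(\xi^s(\Theta^\ell)-\xi^s(\Theta^{\ell-1}))$. Using $\sqrt{\sum A_i\sum B_i}\ge\sum\sqrt{A_iB_i}$ in each degree, together with \eqref{eq:root} and \eqref{eq:root2}, we get
\[
\cE(\Theta^T)\ge\sum_s\lambda_s\Big[\sqrt{b_s(\xi^s(\vec b)+h_s^2)}+\sum_{\ell=1}^{T-1}\sqrt{(\chi^{\ell+1}_s-\chi^\ell_s)\big(\xi^s(\chi^\ell)-\xi^s(\chi^{\ell-1})\big)}\Big]-\frac CT.
\]
The function $(\xi^s\circ\chi)'$ is Lipschitz and at least $c$. So shifting $\ell$ by one in the last factor changes it by a relative error of at most $C\delta$. Cauchy--Schwarz on each interval then gives $\cE(\Theta^T)\ge\ALG-C/T$.

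Let $\Delta^\ell=\Theta^\ell-\Theta^{\ell-1}$ and $K_\ell=\la\vec\lambda,(\Theta^\ell)'(1)\ra$. Let $D_\ell$ be the largest logarithmic derivative at $t=1$ among the non-zero $\Delta^\ell_s$. Then $D_1=0$ and $K_1\le CT$. We have
\[
\Delta^{\ell+1}_s=a_{s,\ell}^2\,t\int_0^1\sum_{s'}\partial_{s'}\xi^s(\Theta^{\ell-1}+u\Delta^\ell)\,\Delta^\ell_{s'}\de u,
\]
and the factor $\partial_{s'}\xi^s(\cdots)$ has logarithmic derivative at most $CK_\ell$. Hence
\[
D_{\ell+1}\le1+D_\ell+CK_\ell,\qquad K_{\ell+1}\le K_\ell+\delta D_{\ell+1}.
\]
It follows that $1+K_\ell+\sqrt\delta D_\ell$ grows by a factor of at most $1+C\sqrt\delta$ per step. So $K_T\le e^{C\sqrt T}$. Truncating at degree $T^2e^{C\sqrt T}$ and using Lemma~\ref{lem:cont}(b), we obtain $\ALG-\ALG_D\le C/\log^2D$.

\subsection{The Matching Lower Bound}

Write $Q(t)=\la\vec\lambda,\Phi(t)\ra$. The next lemma shows that the cubic interactions force a loss in Cauchy--Schwarz wherever high degrees carry mass.

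\begin{lemma}\label{lem:local}
There is $C_1\ge1$ with the following property. Let $1/2\le t'<t<1$ and $m=Q(t)-Q(t')$. If $Q'(t')\ge Q'(t)/2$ and $mQ'(t)\ge C_1$, then $d(t)\ge cm^2Q'(t)$.
\end{lemma}

\begin{proof}
We estimate $X=\sum_s\lambda_s\big(\Psi_s'(t)\Phi_s'(t')-\Phi_s'(t)\Psi_s'(t')\big)$ in two ways. Let $A(t)=t\nabla^2\xi(\Phi(t))$, so that $\lambda_s\Psi_s'(t)=\lambda_s\xi^s(\Phi(t))+(A(t)\Phi'(t))_s$. The matrix $A(t)$ is symmetric, and all entries of $A(t)-A(t')$ are at least $cm$. Thus for large $C_1$,
\[
X\ge\big\la\Phi'(t'),(A(t)-A(t'))\Phi'(t)\big\ra-CQ'(t)\ge cmQ'(t)^2.
\]

For the upper bound, fix $s$ and set $u_k=\sqrt{\Psi_s'(t)\Phi_{s,k}}$, $v_k=\sqrt{\Phi_s'(t)\Psi_{s,k}}$ and $B=\sqrt{\Phi_s'(t)\Psi_s'(t)}$. Then
\[
\sum_kkt^{k-1}(u_k-v_k)^2=2Bd_s(t),\qquad\sum_kkt^{k-1}(u_k+v_k)^2\le4B^2.
\]
The $s$-th term of $X$ is $\lambda_s\sum_kkt'^{\,k-1}(u_k^2-v_k^2)$. Since $t'<t$, it is at most $\lambda_s\sqrt{8B^3d_s(t)}$. As $Q'(t)\ge1$, we have $B\le CQ'(t)$. So $X\le CQ'(t)^{3/2}\sqrt{d(t)}$, and the lemma follows.
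\end{proof}

\begin{lemma}\label{lem:tight}
If a profile has $\Phi(1)=\vone$ and $\cE(\Phi)=\ALG$, then $\vone$ is super-solvable.
\end{lemma}

\begin{proof}
By \eqref{eq:deficit}, $d\equiv0$. So $\Phi_s=\nu_s+(1-\nu_s)\widehat\Psi_s$, where $\nu_s=\Phi_{s,0}$ and $\widehat\Psi_s=(\Psi_s-h_s^2)/\xi^s(\vone)$. We view these series as probability distributions on the integers.

Fix $s$, and form a new profile $\Phi^\nu$ by changing $\nu_s$ to $\nu$ in this formula, keeping $\widehat\Psi_s$ and the other species fixed. Let $\widehat\Psi^\nu$ be computed from $\Phi^\nu$, and let $\mathsf H^2(f,f')=1-\sum_k\sqrt{f_kf'_k}$. With $\nu$ in place of $\nu_s$,
\[
\cE(\Phi^\nu)=\sum_{s'}\lambda_{s'}\Big[h_{s'}\sqrt{\nu_{s'}}+\sqrt{(1-\nu_{s'})\xi^{s'}(\vone)}\,\big(1-\mathsf H^2(\widehat\Psi_{s'},\widehat\Psi^\nu_{s'})\big)\Big].
\]
Each $\widehat\Psi_{s'}$ is the law of $1$ plus a sum of independent samples from $\Phi_1,\dots,\Phi_r$. The numbers of samples are random, with finite means and a law depending only on $\xi$. By subadditivity of $\mathsf H^2$,
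\[
\mathsf H^2(\widehat\Psi_{s'},\widehat\Psi^\nu_{s'})\le C\big(1-\sqrt{\nu\nu_s}-\sqrt{(1-\nu)(1-\nu_s)}\big).
\]
This is $O(|\nu-\nu_s|)$, and $O(|\nu-\nu_s|^2)$ if $0<\nu_s<1$. Since $\cE(\Phi^\nu)\le\cE(\Phi)$, it follows that $\nu_s$ maximizes the concave function $h_s\sqrt\nu+\sqrt{(1-\nu)\xi^s(\vone)}$. Indeed $\nu_s$ is stationary if it is interior, and an endpoint which is not the maximizer has infinite slope.

Hence $\Phi_s=\Psi_s/(h_s^2+\xi^s(\vone))$. Differentiating, for $0<t<1$ the positive vector $\Phi'(t)$ dominates its image under the matrix with entries $t\,\partial_{s'}\xi^s(\Phi(t))/(h_s^2+\xi^s(\vone))$. So this matrix has Perron eigenvalue at most $1$. Letting $t\uparrow1$ shows that $M^*(\vone)$ is positive semidefinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Only the lower bound remains. Let $\vone$ be strictly sub-solvable, and suppose that $(\ALG-\ALG_{D_n})\log^2D_n\to0$ with $D_n\ge2$. Choose maximizers $\Phi^n$ with $\Phi^n(1)=\vone$, and pass to a coefficientwise limit $\Phi^\infty$. If $\Phi^\infty(1)=\vone$, then $\cE(\Phi^\infty)=\ALG$ by Lemma~\ref{lem:cont}(b), contradicting Lemma~\ref{lem:tight}. So $\mu=1-\la\vec\lambda,\Phi^\infty(1)\ra>0$.

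Fix a power of two $K\ge16C_1/\mu$, let $t_0=1-\mu/(4K)$, and write $Q$ and $d$ for the functions associated with $\Phi^n$. For large $n$ we have $Q(1)-Q(t_0)\ge3\mu/4$. Since $Q'$ is non-decreasing and at most $D_n$, the sets
\[
I_j=\{t\in[t_0,1):2^j\le Q'(t)<2^{j+1}\},\qquad K\le2^j\le D_n,
\]
are intervals. Their masses $m_j=\int_{I_j}Q'$ sum to at least $\mu/2$. Those with $m_j<2C_12^{-j}$ sum to at most $\mu/4$. For each of the others, apply Lemma~\ref{lem:local} with $t'$ the left endpoint of $I_j$ and $t$ in the upper half of $I_j$ by mass. This gives $\int_{I_j}d\ge cm_j^3$. There are at most $\log_2D_n$ such $j$, so \eqref{eq:deficit} and H\"older's inequality give
\[
\ALG-\ALG_{D_n}\ge c\,(\mu/4)^3/(\log_2D_n)^2.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) follows from Theorems~\ref{thm:D}(a) and~\ref{thm:rate}, with $D\le\exp(C\eps^{-1/2})$, or $D\le C\eps^{-3}$ in the super-solvable case.

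For (b), let $\cA_N$ be $\tau$-Lipschitz with $\tau=\exp(c_2\eps^{-1/2})$. Its Jacobian has rank at most $N$, so $\E\|\nabla\cA_N\|_F^2\le\tau^2N$. Its Hermite truncation $\bx$ at degree $D=\lceil\tau^4\rceil$ therefore satisfies $\E\|\cA_N-\Pi\bx\|^2\le N/\tau^2$. By Theorem~\ref{thm:D}(b), the median of $H_N(\cA_N)/N$ is at most $\ALG_D+C/\tau+o(1)$. By Theorem~\ref{thm:rate}, this is less than $\ALG-2\eps$ when $c_2$ and then $\eps$ are small. Finally $\bg\mapsto H_N(\cA_N(\bg))$ is $C\tau\sqrt N$-Lipschitz on $K_N$, and Gaussian concentration gives the stated bound.
\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{Implementation by Message Passing}

The traces in \eqref{eq:z} can be replaced by an explicit Onsager term. We use the notation and the modified model of Section~\ref{sec:alg}.

\begin{proposition}\label{prop:amp}
For $1\le k\le D$, up to an error $o(\sqrt N)$ in $L^2$,
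\begin{equation}\label{eq:amp}
(\bz_k)_s=[\theta^{k-1}]\,\nabla\wtH_N(\bx(\theta))_s-\sum_{k/2\le i<k}\ \sum_{s'}a_{s',i}\,c_{ss',k-1-i}\,(\bx_{2i-k})_s.
\end{equation}
Consequently $\bx$ can be computed up to an error $o(\sqrt N)$, in probability, from $O(\bar pD^2)$ evaluations of $\nabla\wtH_N$.
\end{proposition}

\begin{proof}
Let $\by=\bx(\theta)$, and let $\bw$ have bounded degree and $\E\|\bw\|^2\le N$. Differentiating the identity $\E\wtH_N(\by)=\E\la\by,\bz[\by]\ra$ in the direction $\bw$ gives
\[
\E\la\bw,\nabla\wtH_N(\by)-\bz[\by]\ra=\partial_u\E\la\by,\bz[\by+u\bw]\ra\big|_{u=0}.
\]
Substitute \eqref{eq:iter} for the first $\by$ on the right; the term $\bx_0$ contributes nothing. By Lemma~\ref{lem:id}(b), the expectation on the right is
\[
N\sum_{i=1}^D\theta^i\sum_{s'}\lambda_{s'}a_{s',i}\,[\theta'^{\,i-1}]\,\E\,\xi^{s'}\big(\vR(\bx(\theta'),\by+u\bw)\big)+O(1).
\]
All terms are polynomials of bounded degree in $(\theta,\theta',u)$, so we may differentiate in $u$. By Proposition~\ref{prop:SE} and $\lambda_{s'}\partial_s\xi^{s'}=\lambda_s\partial_{s'}\xi^s$, the derivative is
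\[
\sum_{i=1}^D\theta^i\sum_{s,s'}a_{s',i}\,[\theta'^{\,i-1}]\ \partial_{s'}\xi^s(\Phi(\theta\theta'))\,\E\la\bx(\theta')_s,\bw_s\ra+o(N).
\]
Extract the coefficient of $\theta^{k-1}$, and take $\bw$ proportional to the error in \eqref{eq:amp}. This proves the first claim. The coefficient in \eqref{eq:amp} is found by interpolation from $\bar pD$ gradients. The second claim follows by induction on $k$, since $\nabla\wtH_N$ is $O(1)$-Lipschitz on balls of radius $O(\sqrt N)$ with high probability.
\end{proof}

\subsection{Hardness up to Degree $o(N)$}

We now prove Theorem~\ref{thm:oN}, with the reductions of Subsection~\ref{subsec:not} in force. Write $\wtH_{\bg}$ for the Hamiltonian with disorder $\bg$. The plan is to pull the output of the algorithm back toward the origin in small steps. Each step replaces the output by a center of its values at nearby disorders. The energy lost is bounded by the next lemma, provided that independent displacements from the center are nearly orthogonal. The lemma is a one-step form of the uniform concentration argument of \cite{Sub18,HS23}, and is proved in Appendix~\ref{app}. For $\vec q\,'\preceq\vec q$ let
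\[
\mathsf G(\rho;\vec q\,',\vec q)=\sum_s\lambda_s\sqrt{(q_s-q_s')\big(\xi^s(\vec q)-\rho^2\xi^s(\vec q\,')\big)}.
\]

\begin{lemma}\label{lem:step}
For each $\alpha\in(0,1)$ there are $k\ge1$, $\zeta\in(0,\alpha]$ and $c_1>0$ with the following property. Let $\rho\in[0,1]$, and let $\bg_1,\dots,\bg_k$ be conditionally independent $\rho$-correlated copies of $\bar\bg$. For large $N$, with probability at least $1-e^{-c_1N}$, we have $\bar\bg\in K_N$ and
\[
\frac1k\sum_j\wtH_{\bg_j}(\bx_j)\le\rho\wtH_{\bar\bg}(\bar\bx)+N\mathsf G(\rho;\vec q\,',\vec q)+\alpha N
\]
for all $0\preceq\vec q\,'\preceq\vec q\preceq\vone$ and all $\bar\bx,\bx_1,\dots,\bx_k\in\cB_N$ such that the vectors
\[
\vR(\bar\bx,\bar\bx)-\vec q\,',\quad\vR(\bx_j,\bx_j)-\vec q,\quad\vR(\bx_j-\bar\bx,\bar\bx),\quad\vR(\bx_i-\bar\bx,\bx_j-\bar\bx)\ \ (i\ne j)
\]
have all entries in $[-\zeta,\zeta]$.
\end{lemma}

In \cite{HS23} the orthogonality comes from overlap concentration. Here we force it by conditioning, much as in correlation rounding \cite{RT12}. As in \cite{HS25}, events of probability $e^{-o(N)}$ are affordable.

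For $u>0$, let $\mu_u$ be the law of an $e^{-u}$-correlated pair $(\bg,\bar\bg)$. For $E\subseteq\R^M\times\R^M$ put
\[
\|E\|_u=\sup\big\{\E_{\mu_u}[1_E\,\psi(\bg)\bar\psi(\bar\bg)]:\E\psi^2=\E\bar\psi^2=1\big\}.
\]
This is the norm of a Hilbert--Schmidt operator $T_E$ with non-negative kernel, so it is attained by some $\psi,\bar\psi\ge0$. If $\|E\|_u>0$, the probability measure $\pi=1_E\psi\bar\psi\,\mu_u/\|E\|_u$ has marginal densities $\psi^2$ and $\bar\psi^2$. Testing with $\psi,\bar\psi$ shows that
\begin{equation}\label{eq:sub}
\|F\|_u\ge\pi(F)\|E\|_u\qquad\text{for all }F\subseteq E.
\end{equation}

\begin{lemma}\label{lem:KL}
If $u\le1$ and $\|E\|_u\ge e^{-\kappa u}$, then $\KL(\pi\|\mu_u)\le5\kappa$.
\end{lemma}

\begin{proof}
Let $\rho=e^{-u}$ and $a=\E_\pi\log(\psi\bar\psi)$. This is finite, because $\psi\le P_\rho\bar\psi/\|E\|_u$ has more than two moments, and likewise $\bar\psi$. We have $\KL(\pi\|\mu_u)\le a+\kappa u$. Hypercontractivity gives $\E_{\mu_u}(\psi\bar\psi)^{2/(1+\rho)}\le1$, so the variational formula for entropy gives $\KL(\pi\|\mu_u)\ge2a/(1+\rho)$. Hence $a\le\kappa u(1+\rho)/(1-\rho)\le4\kappa$.
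\end{proof}

Fix $\alpha$ and the constants of Lemma~\ref{lem:step}. A \textbf{state of type $(\beta,\vec q,e)$}, where $\beta\in(0,1]$ and $\vec q\in[0,1]^\sS$, is a set $S\subseteq K_N$ with a map $\bx:S\to\cB_N$ such that for all $\bg\in S$,
\[
\vec q-\zeta\vone\preceq\vR(\bx(\bg),\bx(\bg))\preceq\vec q,\qquad\beta\wtH_{\bg}(\bx(\bg))+\la\bh,\bx(\bg)\ra\ge eN.
\]
Its cost of staying within squared distance $vN$ of a center for time $u$ is
\[
\cost(S,\bx;u,v)=-\log\sup_{\bar\bx:\R^M\to\R^N}\big\|\{(\bg,\bar\bg):\bg\in S,\ \|\bx(\bg)-\bar\bx(\bar\bg)\|^2\le vN\}\big\|_u.
\]
For such a set $E$, the operator $T_ET_E^*$ has norm $\|E\|_u^2$. Its kernel is dominated by $\mu_{2u}$ restricted to pairs $\bg,\bg'\in S$ with $\|\bx(\bg)-\bx(\bg')\|^2\le4vN$. Therefore
\begin{equation}\label{eq:double}
\cost(S,\bx;2u,4v)\le2\,\cost(S,\bx;u,v).
\end{equation}

\begin{lemma}\label{lem:avg}
There are $B,\delta_1>0$, depending only on $\alpha$ and the model, such that the following holds for large $N$. Let $(S,\bx)$ have type $(\beta,\vec q,e)$ and $\cost(S,\bx;u,v_0)\le A$, where $u,v_0\le1$ and $(A+B)/u\le\delta_1N$. Then there are $v\in[0,v_0]$, $\vec q\,'\preceq\vec q$ and a state $(S',\bx')$ of type
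\[
\big(\beta e^{-u},\ \vec q\,',\ e-\beta\mathsf G(e^{-u};\vec q\,',\vec q)-2\alpha\big)
\]
such that $|\la\vec\lambda,\vec q-\vec q\,'\ra-v|\le4\alpha$, and both $\cost(S,\bx;u,v)$ and $\cost(S',\bx';u,v)$ are at most $A+B$.
\end{lemma}

\begin{proof}
Let $\theta\le\alpha$ be small and $L$ large, depending on $k$ and $\zeta$. Starting from $v=v_0$, decrease $v$ by $\theta$ as long as $v\ge\theta$ and doing so raises the cost by at most $L+1$. The final $v$ has cost at most $A+(L+1)/\theta$. Choose a center $\bar\bx$ which is optimal for this $v$ up to an additive $1$ in cost. Projecting it, we may assume $\vR(\bar\bx,\bar\bx)\preceq\vec q$. Let $E$ and $\pi$ be the associated set and measure. By \eqref{eq:sub} and the stopping rule, every function $\hat\bx$ satisfies
\begin{equation}\label{eq:min}
\pi\big(\|\bx(\bg)-\hat\bx(\bar\bg)\|^2\le(v-\theta)N\big)\le e^{-L}.
\end{equation}
Take $\hat\bx=\bar\bx\pm\sqrt\theta\,\bw$, where $\bw=\bw(\bar\bg)$ has $\|\bw\|^2\le N$. Since $\|\bx-\bar\bx\|^2\le vN$ on $E$, we obtain
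\begin{equation}\label{eq:orth}
\pi\big(|\la\bx-\bar\bx,\bw\ra|\ge\sqrt\theta N\big)\le2e^{-L}.
\end{equation}
By averaging, $\bw$ may also depend on independent randomness.

Sample $\bar\bg$ from $\pi$, and then $\bg_1,\dots,\bg_k$ independently from $\pi(\cdot\mid\bar\bg)$. Put $\bx_j=\bx(\bg_j)$. Apply \eqref{eq:orth} with $\bw$ equal to $\bar\bx_s$, to $(\bx_i-\bar\bx)_s$, and to a multiple of $\bh$, and apply \eqref{eq:min} with $\hat\bx=\bar\bx$. With probability at least $3/4$, the two orthogonality conditions of Lemma~\ref{lem:step} hold, and for all $j$,
\[
|\la\bh,\bx_j-\bar\bx\ra|\le\alpha N,\qquad(v-\theta)N\le\|\bx_j-\bar\bx\|^2\le vN.
\]
By Lemma~\ref{lem:KL} and the chain rule, $(\bar\bg,\bg_1,\dots,\bg_k)$ has relative entropy at most $5k\delta_1N$ with respect to the Gaussian law in Lemma~\ref{lem:step}. So the event of that lemma fails with probability at most $(5k\delta_1N+1)/(c_1N)\le1/4$, for small $\delta_1$.

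Thus the set $Y$ of $\bar\bg$ for which all these events hold with positive conditional probability has $\pi(Y)\ge1/2$. Choose $\vec q\,'\in\vec q-\zeta\mathbb Z_{\ge0}^\sS$ such that
\[
S'=\{\bar\bg\in Y:\vec q\,'-\zeta\vone\preceq\vR(\bar\bx,\bar\bx)\preceq\vec q\,'\}
\]
has $\pi(S')\ge\frac12(1+1/\zeta)^{-r}$, and let $\bx'=\bar\bx$. Lemma~\ref{lem:step} shows that $(S',\bx')$ has the stated type. The estimate on $\la\vec\lambda,\vec q-\vec q\,'\ra$ follows from $\|\bx_1\|^2-\|\bar\bx\|^2=\|\bx_1-\bar\bx\|^2+2\la\bx_1-\bar\bx,\bar\bx\ra$. Finally, exchange the roles of $\bg$ and $\bar\bg$, and use $\bx$ as the center for $\bx'$. By \eqref{eq:sub}, $\cost(S',\bx';u,v)\le-\log(\pi(S')\|E\|_u)\le A+B$ for a suitable $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oN}]
Suppose that $\cA_N$ satisfies \eqref{eq:stable} and exceeds $\ALG+\eps$ with probability greater than $\eps$. Let $\eta$ be small in terms of $\eps$. Put $n_*=\lceil(2+\log(1/\eta))/\eta\rceil+1$ and $\alpha=\eta/n_*$.

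Sort the successful disorders in $K_N$ by the value of $\vR(\cA_N,\cA_N)$. This gives a state $(S,\cA_N)$ of type $(1,\vec q^{\,0},\ALG+\eps)$ with $\P[S]\ge a:=\frac\eps2(1+1/\zeta)^{-r}$. Since $P_t$ is positive semidefinite for $t\ge0$, we have $\mu_u(S\times S)\ge a^2$. Let $u_0=2\eta a^2/(\delta N)$. By \eqref{eq:stable}, the two outputs are at squared distance more than $4\eta N$ with $\mu_{u_0}$-probability at most $a^2/2$. Hence
\[
\cost(S,\cA_N;u_0,4\eta)\le A_0:=\log(2/a^2).
\]

Starting from $(u,A)=(u_0,A_0)$, we maintain a state with $\cost(S,\bx;u,4\eta)\le A$. In each round, apply Lemma~\ref{lem:avg} with $v_0=4\eta$.
\begin{itemize}
\item If $v\le\eta$ and $u\le\eta$, keep the state and replace $(u,A)$ by $(2u,2(A+B))$. This is valid by \eqref{eq:double}.
\item Otherwise \emph{move} to the state $(S',\bx')$, and replace $A$ by $A+B$.
\end{itemize}
Stop once $\beta\le\eta$. Throughout, $u\le2\eta$. Each move decreases either $\la\vec\lambda,\vec q\ra$ by at least $\eta/2$ or $\log\beta$ by at least $\eta$. So there are at most $n_*$ moves. Each round increases $A/u$ by $B/u$, and these increments form a geometric series over the doubling rounds. Thus at all times
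\[
(A+B)/u\le\big(A_0+(n_*+3)B\big)/u_0\le\delta_1N,
\]
provided $\delta$ is small in terms of $\eps$. So Lemma~\ref{lem:avg} always applies, and the procedure terminates.

Let $(\beta_n,\vec q^{\,n},e_n)$, $0\le n\le m$, be the successive types, and put $\mathsf p_n=\beta_n^2$. The last state is a non-empty subset of $K_N$, so $e_m\le C\eta+\sum_s\lambda_sh_s\sqrt{q_s^m}$. Summing the losses,
\begin{equation}\label{eq:sum}
\ALG+\eps\le C\eta+\sum_s\lambda_s\Big[h_s\sqrt{q^m_s}+\sum_{n<m}\sqrt{(q_s^n-q_s^{n+1})\big(\mathsf p_n\xi^s(\vec q^{\,n})-\mathsf p_{n+1}\xi^s(\vec q^{\,n+1})\big)}\Big].
\end{equation}
Interpolate the points $(\mathsf p_n,\vec q^{\,n})$ linearly, from $n=m$ to $n=0$. The segments have lengths $\ell_n\le C\eta$, with $\sum_n\ell_n\le C$. On a segment parametrized by $[0,1]$, the derivative of $\mathsf p\cdot\xi^s\circ\chi$ is within $C\ell_n^2$ of its average. So the $n$-th square root in \eqref{eq:sum} is within $C\ell_n^{3/2}$ of the corresponding integral in \eqref{eq:ALG}. The right side of \eqref{eq:sum} is therefore at most $\ALG+C\sqrt\eta$. This is a contradiction for small $\eta$.
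\end{proof}

\begin{thebibliography}{FJSW26}\small
\bibitem[AMS21]{AMS21} A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. arXiv:2001.00904.
\bibitem[BGL14]{BGL14} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[BLM15]{BLM15} M. Bayati, M. Lelarge and A. Montanari. Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.} 25, 2015.
\bibitem[Bol14]{Bol14} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem[DS14]{DS14} A. De and R. Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. STOC 2014.
\bibitem[FJSW26]{FJSW26} D. Fu, C. Jones, Y. Sohn and A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.
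\bibitem[GJW20]{GJW20} D. Gamarnik, A. Jagannath and A. S. Wein. Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics. arXiv:2004.12063.
\bibitem[HS21]{HS21} B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. arXiv:2110.07847.
\bibitem[HS23]{HS23} B. Huang and M. Sellke. Algorithmic threshold for multi-species spherical spin glasses. arXiv:2303.12172.
\bibitem[HS24]{HS24} B. Huang and M. Sellke. Optimization algorithms for multi-species spherical spin glasses. arXiv:2308.09672.
\bibitem[HS25]{HS25} B. Huang and M. Sellke. Strong low degree hardness for stable local optima in spin glasses. arXiv:2501.06427.
\bibitem[HSS26]{HSS26} B. Huang, M. Sellke and N. Sun. Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416.
\bibitem[JP24]{JP24} C. Jones and L. Pesenti. Fourier analysis of iterative algorithms. arXiv:2404.07881.
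\bibitem[Kan12]{Kan12} D. Kane. A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions. FOCS 2012.
\bibitem[Mon19]{Mon19} A. Montanari. Optimization of the Sherrington--Kirkpatrick Hamiltonian. FOCS 2019.
\bibitem[MS26]{MS26} A. Montanari and E. Subag. Tight Lipschitz hardness for solving random polynomial equations. arXiv:2611.28390.
\bibitem[MW22]{MW22} A. Montanari and A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996.
\bibitem[Nua06]{Nua06} D. Nualart. \emph{The Malliavin Calculus and Related Topics}, 2nd edition. Springer, 2006.
\bibitem[RT12]{RT12} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
\bibitem[Sel25]{Sel25} M. Sellke. Tight low degree hardness for optimizing pure spherical spin glasses. arXiv:2504.04632.
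\bibitem[Sub18]{Sub18} E. Subag. Free energy landscapes in spherical spin glasses. arXiv:1804.10576.
\bibitem[Sub21]{Sub21} E. Subag. Following the ground-states of full-RSB spherical spin glasses. arXiv:1812.04588.
\end{thebibliography}

\appendix
\section{Uniform Concentration: Proof of Lemma~\ref{lem:step}}\label{app}

First fix $\bar\bx$ and $\vec q$ with $\vR(\bar\bx,\bar\bx)=\vec q\,'$, and let $\vec\Delta=\vec q-\vec q\,'$. On the band $V=\{\bv:\vR(\bv,\bar\bx)=0,\ \vR(\bv,\bv)=\vec\Delta\}$, define
\[
Y_j(\bv)=\wtH_{\bg_j}(\bar\bx+\bv)-\rho\wtH_{\bar\bg}(\bar\bx)-\rho\la\nabla\wtH_{\bar\bg}(\bar\bx),\bv\ra.
\]
With $\vR=\vR(\bv,\bv')$, the covariances are
\begin{align*}
\E Y_j(\bv)Y_j(\bv')&=N\omega(\vR),\qquad\omega(\vR):=\xi(\vec q\,'+\vR)-\rho^2\xi(\vec q\,')-\rho^2\la\nabla\xi(\vec q\,'),\vR\ra,\\
\E Y_i(\bv)Y_j(\bv')&=N\rho^2\big[\xi(\vec q\,'+\vR)-\xi(\vec q\,')-\la\nabla\xi(\vec q\,'),\vR\ra\big]\qquad(i\ne j).
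\end{align*}
The polynomial $\omega$ has non-negative coefficients, and $1-\prod_iy_i\le\sum_i(1-y_i)$ for $y_i\in[-1,1]$. Hence $\omega(\vec\Delta)-\omega(\vR)\le\la\nabla\omega(\vec\Delta),\vec\Delta-\vR\ra$. Compare $Y_j$ with the linear process of covariance $N\la\nabla\omega(\vec\Delta),\vR\ra$. The Sudakov--Fernique inequality gives
\[
\E\sup_VY_j\le N\sum_s\sqrt{\lambda_s\Delta_s\,\partial_s\omega(\vec\Delta)}=N\mathsf G(\rho;\vec q\,',\vec q).
\]

Call $(\bar\bx,\bar\bx+\bv_1,\dots,\bar\bx+\bv_k)$ \emph{exact} if all $\bv_j\in V$ and $\vR(\bv_i,\bv_j)=0$ for $i\ne j$. For an exact configuration the $Y_j(\bv_j)$ are independent, so their average has variance at most $N\xi(\vone)/k$. By the Borell--TIS inequality, the supremum of this average exceeds $N(\mathsf G+\alpha/4)$ with probability at most $e^{-ck\alpha^2N}$. If $\bar\bg\in K_N$, the average of the gradient terms is at most $CN/\sqrt k$, since $\|\frac1k\sum_j\bv_j\|\le\sqrt{N/k}$.

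Now assume that $\bar\bg$ and all $\bg_j$ lie in $K_N$, and let $\alpha'$ be small in terms of $\alpha$. In each species take a fine net of directions for $\bar\bx_s$, and a fine grid of pairs $q_s'\le q_s$. This gives at most $e^{C(\alpha')N}$ pairs $(\bar\bx,\vec q)$, independently of $k$. Any exact configuration can be carried to one based at a net point by a small rotation in each species, followed by rescaling $\bar\bx_s$ and the $(\bv_j)_s$. This moves each point by at most $\alpha'\sqrt N$, and changes $\mathsf G$ by at most $\alpha/8$. Choose $k$ so large that $ck\alpha^2>C(\alpha')+1$ and $C/\sqrt k\le\alpha/8$. A union bound proves the inequality, with $3\alpha/4$ in place of $\alpha$, for all exact configurations.

Finally, under the hypotheses of the lemma, the normalized Gram matrix of $(\bar\bx_s,(\bx_1-\bar\bx)_s,\dots,(\bx_k-\bar\bx)_s)$ is entrywise within $4\zeta$ of that of an exact configuration. By the polar decomposition and continuity of the matrix square root, the points are within $\alpha'\sqrt N$ of an exact configuration once $\zeta$ is small in terms of $k$ and $\alpha'$. The gradient bound on $K_N$ completes the proof.\qed

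\end{document}
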